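\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\emu}{\bar\mu}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\title{Factor of IID perfect matchings\\ in vertex transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Cayley graph of an infinite finitely generated group has a factor of IID perfect matching if and only if the group is not of the form $\Delta\rtimes\Z$ with $\Delta$ finite of odd order. This settles a problem of Lyons and Nazarov, which had been solved for non-amenable groups by Cs\'oka and Lippner and for bipartite graphs by Bowen, Kun and Sabok. We also obtain the classification for all infinite vertex transitive graphs, unimodular or not.

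The main tool is a matching theorem for Borel graphs that needs neither expansion, nor hyperfiniteness, nor invariance of the measure. It shows, for example, that a non-bipartite Cayley graph with one or infinitely many ends has a measurable perfect matching in every free action of the group.
\end{abstract}

\section{Introduction}

Let $G$ be an infinite, connected, locally finite graph, and let $\Gamma$ be a group of automorphisms acting transitively on its vertices. The basic example is a finitely generated group acting on one of its Cayley graphs. Label the vertices by independent uniform numbers from $[0,1]$. A \emph{$\Gamma$-factor of IID perfect matching} is a measurable rule that commutes with $\Gamma$ and almost surely turns the labels into a perfect matching of $G$.

Lyons and Nazarov~\cite{LN} asked which Cayley graphs have such a matching (see also \cite[Question 13.5]{KM}). They noted that the usual Cayley graph of $\Z$ has none, and constructed one in every bipartite non-amenable Cayley graph. Cs\'oka and Lippner~\cite{CL} did so in every non-amenable Cayley graph. Bowen, Kun and Sabok~\cite{BKS} solved the problem for all bipartite Cayley graphs; their paper also describes the earlier results on abelian groups. This left the non-bipartite amenable graphs, and Question 1.5 of~\cite{BKS} asks whether every one-ended Cayley graph has a factor of IID perfect matching. We answer this question affirmatively and complete the classification.

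\begin{theorem}\label{thm:cayley}
Let $G$ be a Cayley graph of an infinite finitely generated group $\Gamma$. Then $G$ has a $\Gamma$-factor of IID perfect matching if and only if $\Gamma$ is not isomorphic to $\Delta\rtimes\Z$ for a finite group $\Delta$ of odd order.
\end{theorem}

The exceptional groups are the ones found in~\cite{BKS} in the bipartite case. They fail for a parity reason, and parity turns out to be the only obstruction in any transitive graph. Write $\partial A$ for the set of edges with exactly one endpoint in $A$.

\begin{theorem}\label{thm:transitive}
Let $\Gamma$ be a transitive group of automorphisms of an infinite, connected, locally finite graph $G$. Exactly one of the following holds.
\begin{enumerate}
\item $G$ has a $\Gamma$-factor of IID perfect matching.
\item There are a vertex set $A$ with $\partial A$ finite and an element $\gamma\in\Gamma$ such that $A\triangle\gamma A$ is finite and has odd size.
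\end{enumerate}
The second alternative is possible only if $G$ has two ends.
\end{theorem}

The earlier proofs rely on a property of the underlying measure preserving graph: expansion in~\cite{LN,CL} and hyperfiniteness in~\cite{BKS}. Odd cycles are the source of the difficulties in~\cite{CL} and are excluded in~\cite{LN,BKS}. In our proof they are what makes the construction work, and no property of the measure is needed.

\begin{theorem}\label{thm:allmeasures}
Let $G$ be an infinite, connected, locally finite, vertex transitive graph that does not have two ends. Suppose that $G$ is non-bipartite or non-unimodular. Let $\GG$ be a Borel graph whose components are isomorphic to $G$, and let $\mu$ be any Borel probability measure on its vertices. Then $\GG$ has a Borel matching that covers $\mu$-almost every vertex.
\end{theorem}

Thus, for non-bipartite graphs, the theorem of Cs\'oka and Lippner holds for every free action in place of the Bernoulli shift. Neither assumption on $G$ can be omitted. The Cayley graph of $\Z$ with generators $\pm1,\pm2$ is a two-ended counterexample, and Kun~\cite{Kun} showed that the regular trees, which are bipartite and unimodular, are counterexamples too.

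Our strategy is to pass back and forth between matchings that miss a few vertices and fractional matchings that miss none. The hypotheses this requires are collected in the next definition. For a function $x$ on the edges and a finite edge set $F$ we put $x(F)=\sum_{e\in F}x(e)$, and we write $\partial v$ for $\partial\{v\}$.

\begin{defin}\label{def:flexible}
A Borel graph $\GG=(X,E)$ of bounded degree is \emph{flexible} if there are constants $0<a\le 1$ and $b>0$ such that the following hold.
\begin{itemize}
\item[(F1)] There is a Borel function $u:E\to[a,1]$ with $u(\partial v)=1$ for every vertex $v$, and $u(\partial S)\ge1+a$ for every finite set $S$ of odd size at least $3$.
\item[(F2)] For every $k$, the finite connected sets $S$ with $|\partial S|\le k$ have bounded size.
\item[(F3)] For every bounded Borel $f:X\to\mathbb R$ there is a Borel $z:E\to\mathbb R$ with $z(\partial v)=f(v)$ for all $v$ and $\|z\|_\infty\le b\|f\|_\infty$.
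\end{itemize}
\end{defin}

\begin{theorem}\label{thm:flexible}
If $\GG$ is flexible and $\mu$ is any Borel probability measure on its vertices, then $\GG$ has a Borel matching that covers $\mu$-almost every vertex.
\end{theorem}

\begin{remark}
For graphs that are bipartite, unimodular and not two-ended, we quote Theorem~\ref{thm:transitive} from~\cite{LN,BHT,BKS}. All other cases are proved here. Theorem~\ref{thm:flexible} gives its matching as a limit, and we do not claim that the resulting factors are finitary.
\end{remark}

Section~\ref{sec:cuts} studies cuts in transitive graphs and settles the two-ended case. Section~\ref{sec:factor} derives Theorems~\ref{thm:cayley}--\ref{thm:allmeasures} from Theorem~\ref{thm:flexible}, which is proved in Section~\ref{sec:flexible}.

\subsection{Notation and definitions}

Graphs are simple and locally finite. Multigraphs may have parallel edges but no loops. A \emph{transitive graph} is always infinite and connected. It is \emph{unimodular} if $|\Aut(G)_vw|=|\Aut(G)_wv|$ for all adjacent $v,w$, where $\Aut(G)_v$ is the stabilizer of $v$. We write $E(S)$ for the set of edges inside $S$, and we often identify a matching $M$ with its indicator function $\one_M$.

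\begin{defin}
An \emph{Edmonds vector} on a multigraph is a function $x\ge0$ on the edges such that $x(\partial v)\le1$ for every vertex $v$, and $x(E(S))\le(|S|-1)/2$ for every finite set $S$ of odd size. It is \emph{perfect} if $x(\partial v)=1$ for all $v$.
\end{defin}

It is enough to check the odd set inequality for connected $S$. If $x(\partial v)=1$ for all $v$, it is equivalent to $x(\partial S)\ge1$. We use two classical theorems. By \emph{Edmonds' theorem}~\cite{Ed}, the Edmonds vectors of a finite multigraph are exactly the convex combinations of its matchings. By \emph{Tutte's theorem}, a finite graph of even order with no perfect matching has a vertex set $Y$ whose removal leaves at least $|Y|+2$ components of odd size.

A \emph{Borel graph} $\GG=(X,E)$ has a standard Borel space as its vertex set and a Borel edge set. Ours have bounded degree, so they have Borel maximal independent sets~\cite{KST}. Choices among finitely many options are made Borel by means of a Borel linear order on $X$. A probability measure $\mu$ on $X$ is \emph{quasi-invariant} if the union of the components meeting a null set is always null. Every Borel probability measure is absolutely continuous with respect to a quasi-invariant one~\cite{KMi}. We measure edge sets by
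\[\emu(F)=\int_X|F\cap\partial v|\,d\mu(v).\]
For a Borel matching $M$, the number $\emu(M)$ is the measure of the set of covered vertices. We call $M$ \emph{almost everywhere perfect} if $\emu(M)=1$.

\begin{defin}
Let $G$ be a transitive graph. The vertices of its \emph{Bernoulli graph} are the $\Aut(G)$-orbits $[\omega,v]$ of pairs consisting of an injective labelling $\omega:V(G)\to[0,1]$ and a vertex $v$. We join $[\omega,v]$ to $[\omega,w]$ whenever $vw\in E(G)$. The measure $\mu$ is the law of $[\omega,v]$ for IID uniform labels and a fixed $v$.
\end{defin}

The vertex set is standard Borel because vertex stabilizers are compact, and $\mu$ does not depend on $v$. The map $v\mapsto[\omega,v]$ is an isomorphism from $G$ onto a component. Pulling back along it turns an almost everywhere perfect matching of the Bernoulli graph into an $\Aut(G)$-factor of IID perfect matching of $G$.

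\section{Cuts and matchings in vertex transitive graphs}\label{sec:cuts}

In this section $G=(V,E)$ is a transitive graph of degree $d$, and $\Gamma\le\Aut(G)$ is transitive. The following is proved in Section 2 of~\cite{CL}.

\begin{lemma}[Cs\'oka--Lippner; the first assertion jointly with Ab\'ert and Terpai]\label{lem:CL}
$G$ has a perfect matching. If $d\ge3$, then either $|\partial S|\ge d+1$ for every finite set $S$ with $|S|\ge2$, or every vertex lies in exactly one clique of size $d$.
\end{lemma}

We call the last possibility the \emph{clique case}. There the edges lying in no $d$-clique form a perfect matching that all automorphisms preserve, so our theorems are trivial.

\begin{lemma}\label{lem:isoperimetry}
If $G$ does not have two ends, then for every $k$ the finite connected sets $S$ with $|\partial S|\le k$ have bounded size.
\end{lemma}

\begin{proof}
Suppose that $S_n$ are such sets with $|S_n|\to\infty$. After adding to $S_n$ the finite components of its complement, we may assume that there are none. The sets $S_n$ contain arbitrarily large balls, so every finite set lies in a translate of some $S_n$. Since $G-S_n$ has at most $k$ components, $G$ has at most $k$ ends.

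Now translate $S_n$ so that it contains a fixed vertex $o$ and misses a neighbor of $o$, and let $S$ be a pointwise subsequential limit. Then $|\partial S|\le k$. There are arbitrarily long paths from $o$ in $S$, and from a neighbor of $o$ in $V\setminus S$. So both sets are infinite, and $G$ has at least two ends. A transitive graph has one, two or infinitely many ends~\cite{Hal}, hence $G$ has two.
\end{proof}

\subsection{The parity obstruction}

Let $A\subset V$ have finite boundary. The elements $\gamma\in\Gamma$ with $A\triangle\gamma A$ finite form a subgroup $\Gamma_A$, and
\[\iota(\gamma)=|\gamma A\setminus A|-|A\setminus\gamma A|\]
is a homomorphism $\Gamma_A\to\Z$. It is unchanged if $A$ is altered in finitely many vertices, and it changes sign if $A$ is replaced by its complement.

\begin{claim}\label{claim:index}
If $\gamma\in\Gamma_A$ has a finite orbit on $V$, then $\iota(\gamma)=0$.
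\end{claim}

\begin{proof}
Some positive power of $\gamma$ fixes a vertex. By local finiteness a further power also fixes every edge of $\partial A$. As $G$ is connected, this power preserves $A$.
\end{proof}

The next lemma is the ergodicity argument used in~\cite{LN,BKS}, in a general form.

\begin{lemma}\label{lem:parity}
If $|A\triangle\gamma A|$ is odd for some $\gamma\in\Gamma_A$, then $G$ has no $\Gamma$-factor of IID perfect matching.
\end{lemma}

\begin{proof}
Suppose that $M$ is one. Every finite set $F$ satisfies $|M\cap\partial F|\equiv|F|\pmod2$. For $F=A\triangle\gamma A$ we have $\partial F=\partial A\triangle\gamma\partial A$, so $|M\cap\partial A|$ and $|M\cap\gamma\partial A|$ have opposite parity. Thus $\gamma$ exchanges the event that $|M\cap\partial A|$ is even with its complement. This event therefore has probability $1/2$ and is invariant under $\gamma^2$. But $\iota(\gamma^2)\ne0$, so all orbits of $\gamma^2$ on $V$ are infinite, and $\gamma^2$ acts ergodically on the IID labels. This is a contradiction.
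\end{proof}

\subsection{Graphs with two ends}

The structure of two-ended transitive graphs is well known. We include a proof of the version we need.

\begin{lemma}\label{lem:layers}
If $G$ has two ends, then $\Gamma$ has a normal subgroup $K$ whose orbits, called \emph{layers}, have a common finite size $m$, and one of the following holds.
\begin{itemize}
\item[(i)] The layers can be numbered $V_i$, $i\in\Z$, so that $\Gamma$ acts on the indices by isometries of $\Z$, and some $\tau\in\Gamma$ maps each $V_i$ to $V_{i+1}$.
\item[(ii)] $\Gamma/K$ is infinite dihedral and acts simply transitively on the layers.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $A$ with $\partial A$ finite and with $A$ and $V\setminus A$ infinite. Each $\gamma A$ differs from one of these two sets in finitely many vertices. So $\Gamma_A$ has index at most $2$, and conjugation by any $\sigma\notin\Gamma_A$ negates $\iota$. Hence $K=\ker\iota$ is normal in $\Gamma$. Also $\sigma^2\in K$ for such $\sigma$, since $\sigma$ commutes with $\sigma^2$.

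Let $F$ be a finite connected set containing the endpoints of $\partial A$. Suppose that $\gamma\in\Gamma_A$ and $\gamma F\cap F=\emptyset$. One of $A,V\setminus A$ misses $\gamma F$, and one of $\gamma A,V\setminus\gamma A$ misses $F$. The intersection of these two sets has no boundary edges, so it is empty. As $A\triangle\gamma A$ is finite and $\partial A\ne\gamma\partial A$, the sets $A$ and $\gamma A$ are strictly nested, and so $\gamma\notin K$. Thus $\gamma F$ meets $F$ for all $\gamma\in K$, and the orbits of $K$ are finite.

By Claim~\ref{claim:index}, $\Gamma_A/K$ acts freely on the layers. It has at most two orbits, so it is infinite cyclic. One orbit gives (i), and two orbits give (ii).
\end{proof}

In case (i) put $A_i=\bigcup_{j>i}V_j$. By transitivity there is a $D$ such that every edge joins layers whose indices differ by at most $D$. So $\partial A_i$ is finite. Since $A_0\triangle\tau A_0=V_1$, Lemma~\ref{lem:parity} applies when $m$ is odd. We show that this is the only bad case.

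\begin{propo}\label{prop:twoends}
In case (ii), and in case (i) with $m$ even, $G$ has a $\Gamma$-factor of IID perfect matching.
\end{propo}

Until the proof of the proposition, assume that (i) holds with $m$ even, and that we are not in the clique case. Then $d\ge3$, since the bi-infinite path has $m=1$.

We define a class $\MM$ of perfect matchings. If $G$ is not bipartite, fix a perfect matching $M_0$, and let $\MM$ consist of those $M$ with $|M\cap\partial A_0|\equiv|M_0\cap\partial A_0|\pmod2$. If $G$ is bipartite, let $s:V\to\{\pm1\}$ be a proper coloring, and define the flux of a function $x$ on the edges by
\[\Phi_i(x)=\sum_{vw\in E,\ v\in A_i,\ w\notin A_i}s(v)\,x(vw).\]
If $x(\partial v)=1$ for all $v$, then
\begin{equation}\label{eq:flux}
\Phi_{i-1}(x)-\Phi_i(x)=\sum_{v\in V_i}s(v).
\end{equation}
Let $u\equiv1/d$, and let $\MM$ consist of those $M$ with $\Phi_i(M)=\Phi_i(u)$ for one, and hence for every, $i$.

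\begin{claim}\label{claim:class}
$\MM$ is non-empty and $\Gamma$-invariant. The parity of $|M\cap\partial A_i|$ is the same for all $M\in\MM$ and all $i$.
\end{claim}

\begin{proof}
The parity does not depend on $i$ because $m$ is even, and it does not depend on $M$ by the definition of $\MM$. The group $\Gamma$ permutes the cuts $\partial A_i$, fixes $u$, and preserves $s$ up to sign. This gives invariance. It remains to show that $\MM\ne\emptyset$ when $G$ is bipartite.

First, $\Phi_0(u)$ is an integer. If some element of $K$ exchanges the colors, then $\Phi_0(u)=-\Phi_0(u)=0$. Otherwise the layers are monochromatic, so $\tau$ must exchange the colors. Then $\Phi_1(u)=-\Phi_0(u)$, and \eqref{eq:flux} gives $\Phi_0(u)=\pm m/2$.

By K\H{o}nig's theorem $E$ is a disjoint union of $d$ perfect matchings. Their average is $u$, so there are perfect matchings with $\Phi_0(M)\le\Phi_0(u)\le\Phi_0(M')$. The components of $M\triangle M'$ are cycles and bi-infinite paths, and finitely many of them meet $\partial A_0$. Switch $M$ along these one at a time. Successive crossings of $\partial A_0$ by a component contribute opposite signs, so each switch changes $\Phi_0$ by at most $1$. Hence the value $\Phi_0(u)$ is attained on the way.
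\end{proof}

Any two members of $\MM$ can be glued together across a long enough gap.

\begin{lemma}\label{lem:glue}
There is an $n_0\ge2D$ with the following property. Let $M,M'\in\MM$ and $j-i\ge n_0$. Let $W$ be obtained from $A_i\setminus A_j$ by deleting the endpoints of $M\cap\partial A_i$ and of $M'\cap\partial A_j$. Then $G[W]$ has a perfect matching.
\end{lemma}

\begin{proof}
By Claim~\ref{claim:class}, $|W|$ is even. Every edge of $\partial W$ meets one of the first or last $D$ layers of $A_i\setminus A_j$, so $|\partial W|\le c:=2Dmd$. If there is no perfect matching, Tutte's theorem gives $Y\subset W$ such that $G[W\setminus Y]$ has $q\ge|Y|+2$ odd components. Summing over all components $C$ of this graph, we have $\sum_C|\partial C|\le c+d|Y|-2|E(Y)|$. Hence
\[\sum_C(|\partial C|-d)+2|E(Y)|\le c.\]
Call an edge \emph{bad} if it lies in $E(Y)$, or in $\partial C$ for a component with $|C|\ge2$. Such components satisfy $|\partial C|\le(d+1)(|\partial C|-d)$ by Lemma~\ref{lem:CL}, while singletons contribute $0$ to the sum. So there are at most $(d+1)c$ bad edges.

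Fix a finite connected subgraph $Q_0$ of $G$ that contains $\partial A_0$, and that contains an odd cycle if $G$ has one. If $n_0$ is large, then for some $k$ with $i+D\le k\le j-D$ the translate $Q=\tau^kQ_0$ lies in $W$ and has no bad edge. Since $Q$ is connected, there are two possibilities.
\begin{itemize}
\item[(a)] $Q$ lies in a single component of $G[W\setminus Y]$.
\item[(b)] Every edge of $Q$ joins $Y$ to a singleton component. Then $G$ is bipartite, and $s$ takes one value on $V(Q)\cap Y$ and the other on $V(Q)\setminus Y$.
\end{itemize}
Let $M^*$ consist of the edges of $M$ inside $W\setminus A_k$ and the edges of $M'$ inside $W\cap A_k$. Let $Z$ be the set of vertices of $W$ missed by $M^*$. It consists of the endpoints of $M\cap\partial A_k$ outside $A_k$ and the endpoints of $M'\cap\partial A_k$ inside $A_k$. In particular $Z\subset V(Q)$.

Every odd component either meets $Z$ or is joined by $M^*$ to a vertex of $Y\setminus Z$. In case (a) this gives $q\le|Y|+1$. In case (b) we have $\sum_{v\in Z}s(v)=\Phi_k(M')-\Phi_k(M)=0$, so $|Z\setminus Y|=|Z\cap Y|$ and $q\le|Z\setminus Y|+|Y\setminus Z|=|Y|$. Both contradict $q\ge|Y|+2$.
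\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twoends}]
The labels order the vertices, and hence order the finite edge sets lexicographically. Whenever we choose from a finite family of finite edge sets, we take the first one. This rule commutes with all automorphisms.

In case (ii), the translation subgroup of $\Gamma/K$ has two orbits on the layers. By connectivity some edge joins layers $V'$ and $V''$ from different orbits. The element of $\Gamma/K$ taking $V'$ to $V''$ is an involution, so the translates of $\{V',V''\}$ partition the layers into pairs. As $K$ is transitive on each layer, the edges between two paired layers form a regular bipartite graph of positive degree. Choose a perfect matching in each of these finite graphs.

In case (i) we may exclude the clique case. Mark $k$ if $V_k$ contains the largest label in the layers $V_l$ with $|l-k|\le n_0+2D$. Almost surely the marks are unbounded in both directions. For each mark $k$ choose one of the finitely many sets
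\[\{e\in M: e\text{ meets }V_{k-D}\cup\dots\cup V_{k+D}\},\qquad M\in\MM.\]
The vertices still uncovered between consecutive marks $k<k'$ form a set $W$ as in Lemma~\ref{lem:glue}, with $i=k+D$ and $j=k'-D-1$. Choose a perfect matching of each such $W$. The construction commutes with $\Gamma$ by Claim~\ref{claim:class}.
\end{proof}

\section{From Borel graphs to factors of IID -- the proofs of Theorems~\ref{thm:cayley}--\ref{thm:allmeasures}}\label{sec:factor}

In this section we take Theorem~\ref{thm:flexible} for granted.

\begin{lemma}\label{lem:F3}
Let $G$ be a transitive graph that is non-bipartite or non-unimodular. Then every Borel graph $\GG$ whose components are isomorphic to $G$ satisfies (F3).
\end{lemma}

\begin{proof}
If $G$ is not bipartite, then there is an odd $\ell$ such that every vertex $v$ lies on a cycle of length $\ell$. Choose one for each $v$ in a Borel way. Let $z_v$ take the values $\frac12,-\frac12,\dots,-\frac12,\frac12$ around this cycle, starting and ending at $v$, and let it vanish elsewhere. Then $z_v(\partial w)$ is $1$ for $w=v$ and $0$ otherwise. Each edge lies on a bounded number of the chosen cycles, so $z=\sum_vf(v)z_v$ works.

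If $G$ is not unimodular, take adjacent $v_0,w_0$ with
\[p=|\Aut(G)_{v_0}w_0|>|\Aut(G)_{w_0}v_0|=q.\]
Write $v\to w$ for the pairs in the orbit of $(v_0,w_0)$. This orients some of the edges, with out-degree $p$ and in-degree $q$ at every vertex. There are finitely many orbits of adjacent pairs, so by compactness they are distinguished by balls of a fixed radius. Hence the orientation transfers to $\GG$ and is Borel. The operator $Tg(v)=\frac1p\sum_{w\to v}g(w)$ on bounded Borel functions has norm at most $q/p<1$. Put $g=\sum_{n\ge0}(-T)^nf$. Let $z(vw)=g(v)/p$ if $v\to w$, and let $z=0$ on unoriented edges. Then $z(\partial v)=g(v)+Tg(v)=f(v)$ and $\|z\|_\infty\le\|f\|_\infty/(p-q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allmeasures}]
As $G$ is not two-ended, its degree $d$ is at least $3$. In the clique case the edges in no $d$-clique form a Borel perfect matching. Otherwise Lemma~\ref{lem:CL} gives (F1) with $u\equiv a=1/d$. Lemmas~\ref{lem:isoperimetry} and~\ref{lem:F3} give (F2) and (F3), so Theorem~\ref{thm:flexible} applies.
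\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
The alternatives exclude each other by Lemma~\ref{lem:parity}. If $G$ has two ends, then the second one holds in case (i) with $m$ odd, and the first one holds otherwise by Proposition~\ref{prop:twoends}. Suppose that $G$ does not have two ends. We show that it has an $\Aut(G)$-factor of IID perfect matching.

If $G$ is non-bipartite or non-unimodular, apply Theorem~\ref{thm:allmeasures} to its Bernoulli graph. So let $G$ be bipartite and unimodular. By \cite[Corollary 3]{BHT}, which extends~\cite{LN}, every connected, non-amenable, unimodular, quasi-transitive, regular bipartite graph has an $\Aut(G)$-factor of IID perfect matching.

If $G$ is amenable, then it cannot have infinitely many ends~\cite{SW}, so it has one. Its Bernoulli graph is a graphing, meaning that $\mu$ is invariant, because $G$ is unimodular. This graphing is well known to be hyperfinite; for instance, it has a measurable one-ended spanning tree by~\cite{Tim}. By \cite[Corollary 1.2]{BKS}, every regular, hyperfinite, one-ended graphing without odd cycles has an almost everywhere perfect matching.
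\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
Suppose that $\Gamma=\Delta\rtimes\Z$ with $|\Delta|$ odd. Let $A$ be the preimage of the positive integers, and let $\gamma$ be a preimage of $1$. Then $|A\triangle\gamma A|=|\Delta|$, and Lemma~\ref{lem:parity} applies.

Conversely, suppose that there is no $\Gamma$-factor of IID perfect matching. By Theorem~\ref{thm:transitive} and Proposition~\ref{prop:twoends}, $G$ has two ends and case (i) of Lemma~\ref{lem:layers} holds with $m$ odd. Since $\Gamma$ acts freely, $|K|=m$, and the transitive subgroup $K\langle\tau\rangle$ is all of $\Gamma$. Thus $\Gamma\cong K\rtimes\Z$.
\end{proof}

\section{Perfect matchings in flexible Borel graphs}\label{sec:flexible}

Let $\GG=(X,E)$ be a Borel graph with degrees at most $d$. In proving Theorem~\ref{thm:flexible} we may assume that $\mu$ is quasi-invariant. We can then freely discard all components that meet a given null set of vertices or edges.

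\subsection{Sketch of the proof}

\begin{enumerate}
\item Let $M$ be a Borel matching that misses a set $U$ of very small measure. Form a weighted average of $M$ and $u$ in which the weight of $M$ rises slowly from $0$ on $U$ to nearly $1$ far from $U$.
\item This violates the degree constraints by a uniformly small amount, which (F3) corrects. Odd sets with a large boundary are safe because every edge keeps some weight. By (F2) the others have bounded size, so the averaging weight is almost constant on them, and the slack in (F1) absorbs the error. We get a perfect Edmonds vector $x$ close to $M$ (Section~\ref{sec:repair}).
\item In any Borel graph of bounded degree, an Edmonds vector can be rounded to a Borel matching with an arbitrarily small loss in a given linear objective. For forests this is done by repeated halving (Section~\ref{sec:forest}). The general case reduces to this one by shrinking tight odd sets and passing to an extreme point (Section~\ref{sec:round}).
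\item Rounding $x$ with a suitable objective gives a matching that is close to $M$ and misses as little as we like. We repeat the procedure with summable changes and take the limit (Section~\ref{sec:final}).
\end{enumerate}

Step 3 combines several known ideas. Shrinking odd sets goes back to Edmonds~\cite{Ed}. Extreme points of the set of measurable fractional matchings are used in the bipartite case by Bowen, Kun and Sabok~\cite{BKS}. Halving along paths is a classical device in edge coloring, and a related approximate result for Borel graphs without odd cycles is due to Greb\'ik~\cite{Gre}. The use of random Borel choices and Fubini's theorem for non-invariant measures is emphasized in~\cite{BBW}.

\subsection{Repairing a matching fractionally}\label{sec:repair}

\begin{lemma}\label{lem:repair}
Let $\GG$ be flexible. For every $0<\eta<1$ there is an integer $L$ with the following property. If $M$ is a Borel matching and $U$ is the set of vertices it misses, then there is a Borel perfect Edmonds vector $x$ such that $x(e)\ge1-2\eta$ for every $e\in M$ whose endpoints are both at distance at least $L$ from $U$.
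\end{lemma}

\begin{proof}
Let $k=2/(a\eta)$. By (F2) there is an $r$ such that finite connected sets with $|\partial S|\le k$ have at most $r$ vertices. Choose $L$ so that
\begin{equation}\label{eq:L}
k(r+bd)/L\le a\eta.
\end{equation}
Define $\phi(v)=(1-\eta)\min\{1,\dist(v,U)/L\}$, where the distance may be infinite. For an edge $e$ let $\phi(e)$ be the smaller of the values at its endpoints. Put
\[x_0(e)=(1-\phi(e))u(e)+\phi(e)\one_M(e).\]
We compare $x_0$ with the averages $x^v=(1-\phi(v))u+\phi(v)\one_M$, in which the weight is frozen at a vertex $v$. Since $\phi$ vanishes on $U$, we have $x^v(\partial v)=1$ for all $v$. If both endpoints of $e$ are within distance $j$ of $v$, then
\begin{equation}\label{eq:frozen}
|x_0(e)-x^v(e)|\le j/L.
\end{equation}
In particular $|1-x_0(\partial v)|\le d/L$. By (F3) there is a Borel $z$ with $\|z\|_\infty\le bd/L$ such that $x=x_0+z$ satisfies $x(\partial v)=1$ for all $v$. By \eqref{eq:L} we have $\|z\|_\infty\le a\eta/2$. Hence $x\ge a\eta/2=1/k$ on all edges, and $x(e)\ge1-2\eta$ on the edges named in the statement.

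It remains to show that $x(\partial S)\ge1$ for every finite connected $S$ of odd size at least $3$. This is clear if $|\partial S|\ge k$. Otherwise $|S|\le r$. Pick $v\in S$, taking $v\in U$ if $S$ meets $U$. Then either $\phi(v)=0$, or $M$ covers the odd set $S$ and so contains an edge of $\partial S$. In both cases (F1) gives
\[x^v(\partial S)\ge(1-\phi(v))(1+a)+\phi(v)\ge1+a\eta.\]
By \eqref{eq:frozen} and \eqref{eq:L}, $x(\partial S)\ge1+a\eta-k(r+bd)/L\ge1$.
\end{proof}

\subsection{Rounding on graphs with few cycles}\label{sec:forest}

This subsection and the next do not use flexibility.

\begin{claim}\label{claim:average}
Let $\nu$ be a finite signed measure on the edges of a Borel multigraph, and let $y$ be a Borel function from the edges to $[0,1]$. Suppose we are given a Borel family of disjoint finite edge sets $Q$, and in a Borel way finite sets $R_Q\subset[0,1]^Q$, such that $y|_Q$ lies in the convex hull of $R_Q$. Then every $y|_Q$ can be replaced by an element of $R_Q$, in a Borel way, without decreasing $\int y\,d\nu$.
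\end{claim}

\begin{proof}
Write $y|_Q$ as a convex combination of $R_Q$, taking the coefficient vector of least Euclidean norm so that the choice is Borel. Divide $[0,1)$ into intervals with these lengths. A single number $t\in[0,1)$ then selects an element of every $R_Q$, and so defines a Borel function $y_t$. We have $\int_0^1y_t(e)\,dt=y(e)$ for every $e$. By Fubini's theorem some $y_t$ is as required.
\end{proof}

\begin{lemma}\label{lem:forest}
Let $\HH$ be a Borel multigraph of bounded degree in which every component has at most one cycle, two parallel edges counting as a cycle. Let $y$ be a Borel Edmonds vector on $\HH$, and let $\nu$ be a finite signed measure on the edges. For every $\ep>0$ there is a Borel matching $N$ with $\nu(N)\ge\int y\,d\nu-\ep$.
\end{lemma}

\begin{proof}
After deleting the negative set of a Hahn decomposition, we may assume that $\nu\ge0$. We may treat the components with and without a cycle separately.

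In the components with a cycle, delete the edges at distance more than $R$ from the cycle. The loss tends to $0$ as $R\to\infty$. What remains has finite components, and Edmonds' theorem and Claim~\ref{claim:average} finish this case.

Now let $\HH$ be acyclic. Round $y$ down to multiples of $2^{-n}$, which loses little if $n$ is large. We show that if the values of $y$ are multiples of $2^{-j}$, where $j\ge1$, then they can be made multiples of $2^{-j+1}$ with an arbitrarily small loss, keeping $y\ge0$ and $y(\partial v)\le1$. After $n$ such steps $y$ is a matching.

Call an edge \emph{odd} if $2^jy(e)$ is odd. At every vertex pair up the odd edges, leaving at most one unpaired. This arranges the odd edges into finite or infinite paths. Given $r$, choose disjoint Borel sets $J_1,\dots,J_r$ of odd edges in turn, each maximal subject to its elements being at least $r$ steps apart along the paths. Among any $r$ consecutive edges of a path, one lies outside $J_1\cup\dots\cup J_{i-1}$, and by maximality it is within $r$ steps of $J_i$. So removing any one $J_i$ leaves only finite paths. Let $J$ be the one of least measure, so that $\nu(J)\le\nu(E(\HH))/r$.

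Subtract $2^{-j}$ from $y$ on $J$. Along each remaining finite path, add and subtract $2^{-j}$ alternately. There are two ways to do so and their average is $y$, so by Claim~\ref{claim:average} this costs nothing. At a vertex $v$, the total weight of a pair of edges does not increase. An unpaired edge gains at most $2^{-j}$, but if there is one, then $2^jy(\partial v)$ was odd and so $y(\partial v)\le1-2^{-j}$. Thus the constraints are kept, and the loss tends to $0$ as $r\to\infty$.
\end{proof}

\subsection{Shrinking tight sets}\label{sec:round}

\begin{propo}\label{prop:round}
Let $x$ be a Borel Edmonds vector on $\GG$, and let $w\ge0$ be a bounded Borel function on $E$. For every $\ep>0$ there is a Borel matching $M$ with
\[\int_Mw\,d\emu\ge\int wx\,d\emu-\ep.\]
\end{propo}

The proof occupies this subsection. Write $d\nu=w\,d\emu$, fix $0<\delta<1$, and put $\theta=(1-\delta)\int x\,d\nu$.

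\begin{defin}
A \emph{cell structure} $\FF$ is a Borel partition of $X$ into finite connected sets, called cells. Edges between different cells are \emph{external}. They are the edges of the multigraph $\GG/\FF$ obtained by contracting the cells. Let $\KK(\FF)\subset L^2(E,\emu)$ consist of the functions $y:E\to[0,1]$ that satisfy the following in almost every component.
\begin{itemize}
\item[(K1)] For every cell $C$, the restriction of $y$ to $E(C)\cup\partial C$ is a convex combination of matchings that have at most one edge in $\partial C$.
\item[(K2)] For every cell $C$, we have $y(\partial C)\le1-\delta|C|$.
\item[(K3)] If $S$ is a connected union of $j$ cells, where $j\ge3$ is odd, then the external edges inside $S$ have total weight at most $(j-1)/2$.
\end{itemize}
A set $S$ with equality in (K3) is \emph{tight}. The structure $\FF$ is \emph{good} if $\int y\,d\nu\ge\theta$ for some $y\in\KK(\FF)$.
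\end{defin}

By (K2) and (K3), $y$ is an Edmonds vector on $\GG/\FF$. By (K2), cells have at most $1/\delta$ vertices, and the weight in (K3) is at most $(j-\delta|S|)/2$. So for $|S|>1/\delta$, condition (K3) follows from (K2), with strict inequality.

Each condition is closed and convex and involves finitely many edges. Since $L^2$-convergent sequences have almost everywhere convergent subsequences, $\KK(\FF)$ is closed. It is also convex and bounded, hence weakly compact. The partition into singletons is good, as $y=(1-\delta)x$ shows.

Given $y\in\KK(\FF)$, we fix in a Borel way, for each cell $C$, the law of a random matching $N_C$ that witnesses (K1). Thus $N_C\cap\partial C$ equals $\{e\}$ with probability $y(e)$, and is empty with probability $1-y(\partial C)>0$.

\begin{claim}\label{claim:merge}
Let $y\in\KK(\FF)$, and let $\FF'$ be obtained by turning each member of a Borel family of disjoint tight sets into a single cell. Then $y\in\KK(\FF')$.
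\end{claim}

\begin{proof}
Let $S$ be a new cell, made of $j$ old cells $C$. Then
\[y(\partial S)=\sum_{C\subset S}y(\partial C)-(j-1)\le1-\delta|S|,\]
which is (K2). In any union of cells containing $S$, the merge lowers the number of cells by the even number $j-1$, and lowers the external weight by $(j-1)/2$. So (K3) is preserved.

For (K1), apply Edmonds' theorem to the finitely many edges of $\GG/\FF$ that meet $S$. This gives a random matching $N$ of $\GG/\FF$ that contains each such edge $e$ with probability $y(e)$. It has at most $(j-1)/2$ edges inside $S$, so by tightness it always has exactly that many. Hence it has at most one edge in $\partial S$. For every old cell $C\subset S$, add to $N$ a sample of $N_C\cap E(C)$ conditioned on $N_C\cap\partial C=N\cap\partial C$. The result is a matching of $\GG$. As $N\cap\partial C$ and $N_C\cap\partial C$ have the same law, its expectation is $y$ on $E(S)\cup\partial S$.
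\end{proof}

\begin{claim}\label{claim:maximal}
There are a cell structure $\FF$ and an extreme point $y$ of $\KK(\FF)$ such that $\int y\,d\nu\ge\theta$ and almost every component contains no tight set.
\end{claim}

\begin{proof}
For a good $\FF$ let $\sigma(\FF)\le1/\delta$ be the expected size of the cell of a $\mu$-random vertex. Let $\FF_0$ be the partition into singletons. Let $\FF_{n+1}$ be a good coarsening of $\FF_n$ for which $\sigma$ is within $2^{-n}$ of its supremum over all good coarsenings of $\FF_n$. Since the cells have bounded size, the cell of each vertex eventually stabilizes. Let $\FF$ be the limit.

This structure is good. Indeed, take $y_n\in\KK(\FF_n)$ with $\int y_n\,d\nu\ge\theta$. By weak compactness and Mazur's lemma, there are finite convex combinations of $y_n,y_{n+1},\dots$ that converge almost everywhere as $n\to\infty$. Any one of the conditions defining $\KK(\FF)$ involves finitely many cells, so $y_n$ satisfies it for all large $n$. Hence the limit lies in $\KK(\FF)$, and its integral is at least $\theta$. By construction, no good coarsening of $\FF$ has a larger value of $\sigma$.

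By the Krein--Milman theorem, the maximum of $\int y\,d\nu$ over $\KK(\FF)$ is attained at an extreme point $y$. Its tight sets are connected and have bounded size, so there is a Borel maximal family of disjoint tight sets. By Claim~\ref{claim:merge}, merging them gives a good coarsening of $\FF$. This cannot increase $\sigma$, so their union is null. By maximality it meets every component that contains a tight set, and quasi-invariance finishes the proof.
\end{proof}

Fix such $\FF$ and $y$, and discard the exceptional components. Let $\HH\subset\GG/\FF$ consist of the external edges with $y(e)>0$. This is a Borel multigraph with degrees at most $d/\delta$. For a cell $C$ and an edge $e\in\partial C$ of $\HH$, let $y_C^e$ be the expectation of $N_C\cap E(C)$ given that $N_C\cap\partial C=\{e\}$. Define $y_C^0$ in the same way, given that $N_C\cap\partial C=\emptyset$.

We lift each bounded Borel function $h$ on $E(\HH)$ to a function $\Lambda h$ on $E$. It equals $h$ on $E(\HH)$, it vanishes on the other external edges, and on $E(C)$ it is
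\[y_C^0+\sum_{e\in\partial C\cap E(\HH)}h(e)\,(y_C^e-y_C^0).\]
The map $\Lambda$ is affine, and it takes $h_0=y|_{E(\HH)}$ to $y$. If $h\ge0$ and $h(\partial C)\le1$ for all cells $C$, then $\Lambda h$ satisfies (K1).

\begin{claim}\label{claim:onecycle}
Almost every component of $\HH$ has at most one cycle.
\end{claim}

\begin{proof}
A component with two cycles contains a finite connected subgraph with more edges than vertices. So if the claim fails, then for some $n$ the components of $\GG$ containing such a subgraph $Q\subset\HH$ with at most $n$ edges form a set of positive measure. Take a Borel maximal family of these $Q$ whose underlying vertex sets in $\GG$ are at mutual distance more than $1/\delta$. By quasi-invariance, any Borel set containing an edge of each chosen $Q$ has positive $\emu$-measure.

Counting dimensions, each chosen $Q$ supports a non-zero rational vector $z_Q$ with $z_Q(\partial C)=0$ for all cells $C$. Only finitely many connected sets $S$ with $|S|\le1/\delta$ meet $Q$, and none of them is tight. So we can scale $z_Q$ down until $h_0\pm z_Q$ is non-negative and satisfies (K3) for these sets. Let $z=\sum_Qz_Q$.

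Both functions $\Lambda(h_0\pm z)$ satisfy (K1) and (K2). They satisfy (K3) for $|S|\le1/\delta$, because such an $S$ meets at most one $Q$. For larger $S$, (K3) follows from (K2). They are therefore distinct elements of $\KK(\FF)$ with average $y$, which contradicts extremality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
The formula $\nu'(F)=\int(\Lambda\one_F-\Lambda0)\,d\nu$ defines a finite signed measure on $E(\HH)$, by dominated convergence. It satisfies
\[\int\Lambda h\,d\nu=\int\Lambda0\,d\nu+\int h\,d\nu'.\]
By Claim~\ref{claim:onecycle} we can apply Lemma~\ref{lem:forest} to $h_0$ and $\nu'$. We get a Borel matching $N$ of $\HH$ with $\int\Lambda\one_N\,d\nu\ge\int y\,d\nu-\delta$.

Inside each cell, $\Lambda\one_N$ is a convex combination of matchings that avoid the endpoints of $N$. By Claim~\ref{claim:average} we can select one of them in each cell without decreasing the integral. Together with $N$ they form a Borel matching $M$ of $\GG$ with
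\[\nu(M)\ge(1-\delta)\int x\,d\nu-\delta.\]
Since $\delta$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flexible}}\label{sec:final}

Let $\GG$ be flexible. Repairing and then rounding improves a nearly perfect matching while changing little of it.

\begin{lemma}\label{lem:improve}
For every $0<\ep<1$ there is a $\beta>0$ with the following property. If $M$ is a Borel matching with $\emu(M)>1-\beta$, then for every $\beta'>0$ there is a Borel matching $M'$ with $\emu(M')>1-\beta'$ and $\emu(M\setminus M')\le\ep$.
\end{lemma}

\begin{proof}
Take $L$ from Lemma~\ref{lem:repair} for $\eta=\ep/4$, and let $B_L(v)$ be the ball of radius $L$ around $v$. By quasi-invariance, the finite measure $U\mapsto\int|U\cap B_L(v)|\,d\mu(v)$ is absolutely continuous with respect to $\mu$. So there is a $\beta>0$ such that the $L$-neighborhood of any set of measure less than $\beta$ has measure less than $\ep/4$.

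Given $M$, let $x$ be the perfect Edmonds vector from Lemma~\ref{lem:repair}. Then
\[\int x\,d\emu=1\qquad\text{and}\qquad\int_M(1-x)\,d\emu\le2\eta+\frac\ep4=\frac{3\ep}4.\]
Take $T>1/\beta'$, and apply Proposition~\ref{prop:round} with $w=T+\one_M$ and error $\ep/4$. We get a Borel matching $M'$ with
\[T\emu(M')+\emu(M\cap M')\ge T+\emu(M)-\ep.\]
Equivalently, $T(1-\emu(M'))+\emu(M\setminus M')\le\ep$. Both terms on the left are non-negative, and the lemma follows.
\end{proof}

For $n\ge1$ let $\beta_n\le2^{-n}$ be as in Lemma~\ref{lem:improve} for $\ep=2^{-n}$. By (F1), $u$ is a perfect Edmonds vector. So Proposition~\ref{prop:round} with $w\equiv1$ gives a Borel matching $M_1$ with $\emu(M_1)>1-\beta_1$. Lemma~\ref{lem:improve} then yields Borel matchings $M_2,M_3,\dots$ with
\[\emu(M_n)>1-\beta_n\qquad\text{and}\qquad\emu(M_n\setminus M_{n+1})\le2^{-n}.\]
The edges that belong to $M_n$ for all large $n$ form a Borel matching $M$. For every $n$,
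\[\emu(M)\ge\emu(M_n)-\sum_{j\ge n}2^{-j}\ge1-3\cdot2^{-n}.\]
Hence $M$ is almost everywhere perfect, and Theorem~\ref{thm:flexible} is proved.\qed

\end{document}
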